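\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[english]{babel}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\arabic*)}}
\usepackage[colorlinks, citecolor = blue, linkcolor = blue]{hyperref}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rmap}{\dashrightarrow}
\def\Bir{\mathrm{Bir}}
\def\Der{\mathrm{Der}}
\def\PGL{\mathrm{PGL}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\Gm{\mathbb{G}_m}
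\def\kk{\mathbf{k}}
\def\uu{\mathfrak{u}}

\begin{document}

\title[The embedding problem for algebraic subgroups of $\Bir(\PP^n)$]{The embedding problem for algebraic subgroups of Cremona groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
	We show that for each $n\geq 4$, no algorithm decides whether a linear algebraic group is isomorphic to an algebraic subgroup of $\Bir(\PP^n)$. In each of these dimensions, we also give a ruled variety $X$ such that the same problem for $\Bir(X)$ is undecidable for connected groups.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $\kk$ of characteristic $0$. An algebraic group \emph{embeds} in $\Bir(X)$ if it has a faithful birational action on the variety $X$, or equivalently a faithful regular action on a variety birational to $X$ \cite{Weil}. The classical way to describe the algebraic subgroups of $\Bir(\PP^n)$ is to list the maximal ones. For connected groups, this was done by Enriques when $n=2$ and by Umemura when $n=3$ (see \cite{Enriques,Umemura,BFT}), and Blanc removed the connectedness assumption when $n=2$ \cite{Blanc}. In arbitrary dimension, Demazure treated the subgroups of maximal rank \cite{Demazure}. Recent contributions include \cite{FlorisZikas,FongZimmermann}.

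The maximal subgroups do not always account for the others. Fong and Zikas constructed connected algebraic subgroups of $\Bir(C\times \PP^n)$, with $C$ an irrational curve, which lie in no maximal one \cite{FongZikas}. Such subgroups were then found in $\Bir(\PP^n)$ by Fanelli, Floris and Zimmermann for $n\geq 5$ \cite{FFZ}, and by Koll\'ar for $n\geq 4$ \cite{Kollar}. These results rule out one form of classification, but not classification itself. The least one could ask for is to forget the actions and to determine \emph{which groups} embed in $\Bir(\PP^n)$. This is the \emph{embedding problem}; see \cite{Prokhorov} for finite simple groups in dimension three, and the survey \cite{Dolgachev}. We prove that it has no algorithmic solution from dimension four on. Below, an algebraic group is given by equations with rational coefficients in some $\GL_N$.

\begin{theoremA}\label{TheoremA}
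	There is an algorithm which associates to every polynomial $P\in \ZZ[x_1,\ldots,x_m]$ a linear algebraic group $G_P=U_P\rtimes (\ZZ/2\ZZ)^4$, with $U_P$ unipotent of class two, such that for every $n\geq 4$ the following are equivalent:
	\begin{enumerate}
		\item\label{A1} $P$ has a zero in $\ZZ^m$;
		\item\label{A2} $G_P\times \Gm^{n-4}$ embeds in $\Bir(\PP^n)$;
		\item\label{A3} $G_P\times \Gm^{n-4}$ embeds in $\Bir(X)$ for some rationally connected variety $X$ of dimension at most $n$.
	\end{enumerate}
	In particular, for each $n\geq 4$, no algorithm decides whether a linear algebraic group embeds in $\Bir(\PP^n)$.
\end{theoremA}

The last assertion follows from the negative solution of Hilbert's tenth problem: no algorithm decides whether \ref{A1} holds \cite{Matiyasevich}. Thus the Cremona dimension of a linear algebraic group, that is, the least $n$ such that it embeds in $\Bir(\PP^n)$, is not computable. For connected groups, we obtain the same conclusion on products with a projective space similar to those of \cite{FongZikas}.

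\begin{theoremA}\label{TheoremB}
	Let $C_1$ and $C_2$ be the smooth projective curves of genus two with affine equations $y^2=s^6+1$ and $y^2=s^6+s$. For each $n\geq 2$, no algorithm decides whether a connected nilpotent linear algebraic group embeds in $\Bir(C_1\times C_2\times \PP^n)$.
\end{theoremA}

Our starting point is the following observation. The unipotent groups in \cite{FongZikas} are spaces of functions on a base $S$, acting by translations on the fibres of $S\times \PP^1\to S$. As abstract algebraic groups, they only remember their dimension. A group of unipotent triangular matrices acting on the fibres of $S\times \PP^2\to S$ remembers much more, because its commutators record products of functions. We use this to attach a group to any system of polynomial equations, in such a way that the faithful actions with two-dimensional orbits correspond to solutions in the field of invariant functions. Kim and Roush proved that Hilbert's tenth problem is undecidable over $\mathbb{C}(t_1,t_2)$ \cite{KimRoush}, but this does not suffice here. Indeed, an action can be pulled back along any cover of $S$, so the field of invariants is an \emph{unknown} extension of $\kk(t_1,t_2)$, of unbounded degree. The factor $(\ZZ/2\ZZ)^4$ forces this degree to be odd and spreads out the ramification. We show that this is enough to encode the integers in all such extensions at once.

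The encoding follows \cite{KimRoush} in using the twisted elliptic curves of Denef \cite{Denef} together with Tsen's theorem. Eisentr\"ager extended the result of Kim and Roush to any fixed function field of dimension at least two \cite{Eisentraeger}, by means of elliptic curves of rank one provided by Moret-Bailly \cite{MoretBailly}. In our situation the rank is not under control, and we replace it by an inequality between intersection numbers. Rewriting equations in elementary steps goes back to von Staudt and Mn\"ev \cite{Mnev}, and encoding a variety in the commutator of a nilpotent group of class two is a known device (see e.g.\ \cite{duSautoy}). Earlier undecidability results in algebraic geometry are surveyed in \cite[Section 12]{Poonen}. By contrast, finitely generated subgroups of Cremona groups have solvable word problem \cite{Cornulier}.

In Section \ref{sec:groups}, we construct the groups and determine their actions (Lemmas \ref{existence} and \ref{converse}). As a first application, we show that the embedding problem for $\Bir(\PP^3)$ contains the problem of finding rational curves on varieties (Proposition \ref{dim3}). In Section \ref{sec:higher}, we prove the uniform version of the theorem of Kim and Roush (Proposition \ref{uniform}), check its hypotheses in Lemmas \ref{rationalcase} and \ref{genustwo}, and deduce Theorems \ref{TheoremA} and \ref{TheoremB}.

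Two cases are not settled here: the embedding problem for $\Bir(\PP^3)$, and the embedding problem for connected groups in $\Bir(\PP^n)$. By Proposition \ref{dim3}, an algorithm for unipotent subgroups of $\Bir(\PP^3)$ would decide whether a variety contains a rational curve. As far as we know, the existence of such an algorithm is an open question.

\section{Groups attached to equations and the case of dimension three}\label{sec:groups}

In this section, $\Gamma$ is a finite group, possibly trivial.

\begin{definition}
	A \emph{$\Gamma$-field} is a finitely generated extension $K$ of $\kk$ with an action of $\Gamma$ by $\kk$-automorphisms. We call it \emph{faithful} if $K\neq \kk$ and the action is faithful.

	A \emph{$\Gamma$-system} consists of unknowns $x_1,\ldots,x_r$ with $r\geq 1$, some of which are marked, and of finitely many polynomial equations with integer coefficients in the \emph{symbols} $\gamma x_i$, where $\gamma\in \Gamma$. A \emph{solution} in a $\Gamma$-field $K$ is an element of $K^r$ which satisfies the equations and whose marked coordinates do not lie in $\kk$.

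	A $\Gamma$-system is \emph{elementary} if all unknowns are marked, each equation has the form $xy=z$ or $x+y=1$ with pairwise distinct symbols $x,y,z$, and each unknown occurs in an equation of the second form.
\end{definition}

The first lemma allows us to use auxiliary independent variables.

\begin{lemma}\label{specialize}
	Let $K$ be a faithful $\Gamma$-field, and let $K'$ be obtained from $K$ by adjoining finitely many independent variables, permuted freely by $\Gamma$. Consider finitely many finite subsets of $K'$, each linearly independent over $\kk$. Then there exist a $\Gamma$-stable $K$-subalgebra $\mathcal{O}\subset K'$ containing them, and a $\Gamma$-equivariant homomorphism of $K$-algebras $\mathcal{O}\to K$ under which each of them remains linearly independent over $\kk$.
\end{lemma}

\begin{proof}
	Write the variables as $\gamma\rho_j$, and choose an affine model $V$ of $K$ on which $\Gamma$ acts regularly and freely. Then $K'=\kk(V\times \mathbb{A}^N)$. The values of $s$ linearly independent functions at $s$ general points form an invertible matrix. We choose such points for each of the subsets. Since $\dim V\geq 1$, we may assume that all the chosen points project to distinct $\Gamma$-orbits of $V$. By interpolation on these orbits, there exist $r_j\in \kk[V]$ such that the graph of $(\gamma r_j)_{\gamma,j}\colon V\to \mathbb{A}^N$ contains all the chosen points. This graph is $\Gamma$-stable. We take for $\mathcal{O}$ the local ring at its generic point, and for $\mathcal{O}\to K$ the restriction to the graph.
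\end{proof}

\begin{lemma}\label{elementary}
	From a $\Gamma$-system $\Sigma$, one can compute an elementary $\Gamma$-system $\Sigma'$ with the following property. If $\Sigma'$ has a solution in a $\Gamma$-field $K$, then so does $\Sigma$; the converse holds when $K$ is faithful.
\end{lemma}

\begin{proof}
	A relation $w=u-v$ with $u\neq 0$ can be written, with two new unknowns $p$ and $q$, as
	\begin{equation}\label{difference}
		up=v,\qquad p+q=1,\qquad uq=w.
	\end{equation}
	We start with unknowns $y_i,\tau_i,\sigma,\theta$ and substitute $x_i=y_i-\tau_i$ in $\Sigma$. Each equation takes the form $\sum_{l=1}^{h}\epsilon_lm_l=0$, where $\epsilon_l=\pm 1$ and the $m_l$ are monomials in the $\gamma y_i$ and $\gamma\tau_i$, possibly repeated. Adding $1-1$, we may assume that $h\geq 2$. We introduce new unknowns and equations of the form $xy=z$ which compute each $\sigma m_l$ from $\sigma$, one factor at a time. Next, we introduce unknowns $s_1,\ldots,s_{h-1}$, set $s_0=s_h=\theta$, and impose $s_l=s_{l-1}+\epsilon_l\sigma m_l$ by means of \eqref{difference} with $v=\sigma m_l$. If $x_i$ is marked, we keep it as an unknown and impose $x_i=y_i-\tau_i$ by means of \eqref{difference}. Finally, for every unknown $x$ obtained so far, we add an unknown $x'$ and the equation $x+x'=1$. Marking all the unknowns, we get an elementary system $\Sigma'$. Since $\sigma\neq 0$ in any solution, a solution of $\Sigma'$ gives one of $\Sigma$.

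	Conversely, take a solution of $\Sigma$ in a faithful $\Gamma$-field $K$, and adjoin independent variables $\gamma\tau_i$, $\gamma\sigma$ and $\gamma\theta$. The construction gives values to all the unknowns of $\Sigma'$, and none of them lies in $\kk$. Indeed, $y_i$ involves $\tau_i$, the products involve $\sigma$, and the $s_l$ and the quotients $\sigma m_l/s_j$ involve $\theta$. For a marked unknown $x_i$, the quotient $\tau_i/(x_i+\tau_i)$ involves $\tau_i$ because $x_i\neq 0$. We conclude by applying Lemma \ref{specialize} to the sets $\{1,x\}$, where $x$ runs over these values.
\end{proof}

From now until Lemma \ref{converse}, we fix an elementary $\Gamma$-system $\Sigma$. An unknown solution may satisfy accidental relations, and these would make the action we want to construct unfaithful. To hide them from the group, we split each symbol $x$ into two \emph{letters} $u_x$ and $v_x$, to be thought of as factors of $x=u_xv_x$.

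\begin{definition}\label{group}
	Let $A=\bigoplus_\ell A_\ell$, where $\ell$ runs over the letters and the $\kk$-vector space $A_\ell$ has basis $a_\ell,a'_\ell$. Let $\mathcal{E}$ be the product of $\Gamma$ with the set of equations of $\Sigma$. We view $(\gamma,e)\in \mathcal{E}$ as the equation obtained by applying $\gamma$ to the symbols of $e$. To each $e\in \mathcal{E}$, we attach a vector space $B_e$ and some arrows between vectors of $B_e$, labelled by letters:
	\begin{enumerate}
		\item if $e$ is $xy=z$, then $B_e$ has basis $b_0,\ldots,b_5$, and the arrows are
		\[
		b_0\xrightarrow{\ u_x\ } b_1\xrightarrow{\ u_y\ } b_2\xleftarrow{\ u_z\ } b_3\xrightarrow{\ v_x\ } b_4\xrightarrow{\ v_y\ } b_5\xleftarrow{\ v_z\ } b_0;
		\]
		\item if $e$ is $x+y=1$, then $B_e$ has basis $b_0,\ldots,b_3$, and the arrows are
		\[
		b_0\xrightarrow{\ u_x\ } b_1\xrightarrow{\ v_x\ } b_3,\qquad b_0\xrightarrow{\ u_y\ } b_2\xrightarrow{\ v_y\ } b_0-b_3.
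		\]
	\end{enumerate}
	Let $B=\bigoplus_{e\in\mathcal{E}} B_e$, and let $R\subset A\otimes B$ be spanned by the tensors $a'_\ell\otimes b-a_\ell\otimes b'$, one for each arrow $b\xrightarrow{\ell}b'$. We set $Z=(A\otimes B)/R$ and write $ab$ for the class of $a\otimes b$. Let $U_\Sigma=A\times B\times Z$ with the group law
	\[
	(a,b,z)(a',b',z')=(a+a',\ b+b',\ z+z'+ab').
	\]
	The group $\Gamma$ permutes freely the letters and the elements of $\mathcal{E}$. Hence it acts on $A$, $B$, $Z$ and $U_\Sigma$, and we define $G_\Sigma=U_\Sigma\rtimes \Gamma$.
\end{definition}

\begin{remark}\label{remarkgroup}
	We record some immediate properties.
	\begin{enumerate}
		\item\label{nozero} A letter labels at most one arrow of each $B_e$, and the two ends of an arrow are linearly independent. So $R$ is the direct sum of its intersections with the blocks $A_\ell\otimes B_e$, and each of these is zero or spanned by a tensor of rank two. It follows that $ab\neq 0$ whenever $a\neq 0$ and $b\neq 0$.
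		\item\label{free} The space $Z$ is the direct sum of the images of the $A\otimes B_e$, each of dimension at least $8\cdot 4-6$. In particular, $Z$ is a free $\kk[\Gamma]$-module and $\dim Z>2$.
		\item The Lie algebra of $U_\Sigma$ is $\uu=A\oplus B\oplus Z$, where $Z$ is central, $A$ and $B$ are abelian, and $[a,b]=ab$.
		\item The group $G_\Sigma$ has a faithful representation on $Z\oplus B\oplus \kk$, in which $(a,b,z)$ sends $(z',b',c)$ to $(z'+ab'+cz,\,b'+cb,\,c)$. Equations of its image over $\QQ$ can be computed from $\Sigma$.
	\end{enumerate}
\end{remark}

In the next two lemmas, we compare the solutions of $\Sigma$ with the actions of $G_\Sigma$.

\begin{lemma}\label{existence}
	If $\Sigma$ has a solution in a faithful $\Gamma$-field $K=\kk(S)$, then $G_\Sigma$ embeds in $\Bir(S\times \PP^2)$.
\end{lemma}

\begin{proof}
	We look for injective $\Gamma$-equivariant $\kk$-linear maps $\alpha\colon A\to K$ and $\beta\colon B\to K$ such that the kernel of $a\otimes b\mapsto \alpha(a)\beta(b)$ is exactly $R$. Given such maps, let $\lambda\colon Z\to K$ be the induced injection. Then
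	\[
	(a,b,z)\mapsto \begin{pmatrix} 1&\alpha(a)&\lambda(z)\\ 0&1&\beta(b)\\ 0&0&1\end{pmatrix}
	\]
	extends to an injective homomorphism $G_\Sigma\to \PGL_3(K)\rtimes \Gamma$. This defines a faithful regular action on $S'\times \PP^2$ for a suitable dense open subset $S'\subset S$.

	By Lemma \ref{specialize}, applied to bases of the images of $A$, $B$ and $Z$, it suffices to construct $\alpha$ and $\beta$ with values in $K'=K(u_x,\rho_\ell,\rho_e)$. Here $u_x$, $\rho_\ell$ and $\rho_e$ are independent variables indexed by the symbols, the letters and the elements of $\mathcal{E}$. We identify each symbol $x$ with its value in $K\setminus \kk$, and set $v_x=x/u_x$. Define
	\[
	\alpha(a_\ell)=\rho_\ell,\qquad \alpha(a'_\ell)=\rho_\ell\,\ell,\qquad \beta_{|B_e}=\rho_e\beta_e,
	\]
	where $\beta_e$ sends the basis of $B_e$ to
	\[
	1,\ u_x,\ u_xu_y,\ \frac{u_xu_y}{u_z},\ \frac{xu_y}{u_z},\ \frac{z}{u_z}\quad \text{if $e$ is $xy=z$},
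	\qquad\qquad 1,\ u_x,\ u_y,\ x\quad \text{if $e$ is $x+y=1$}.
	\]
	These maps are injective and equivariant, and $\ell\beta_e(b)=\beta_e(b')$ for every arrow $b\xrightarrow{\ell}b'$. Hence the kernel contains $R$.

	Because of the factors $\rho_\ell\rho_e$, the kernel is the sum of its intersections with the blocks $A_\ell\otimes B_e$. So it remains to check that every relation $\ell\beta_e(b)=\beta_e(b')$ with $b,b'\in B_e$ is a multiple of one given by an arrow. Consider the multidegree in the variables $u_x$. The space $\beta_e(B_e)$ is graded, and each letter is homogeneous. The degree of a letter is a basis vector or its opposite, and it determines the letter. We may therefore assume that $\beta_e(b)$ and $\beta_e(b')$ are homogeneous and non-zero.

	If $e$ is $xy=z$, the graded pieces of $\beta_e(B_e)$ are six lines, whose degrees in $(u_x,u_y,u_z)$ are
	\[
	(0,0,0),\ (1,0,0),\ (1,1,0),\ (1,1,-1),\ (0,1,-1),\ (0,0,-1).
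	\]
	Two of these differ by a basis vector exactly when they are joined by an arrow. Thus, up to scalars, either there is an arrow $b\xrightarrow{\ell}b'$, or there is an arrow $b'\xrightarrow{\ell'}b$ with $\{\ell,\ell'\}=\{u_w,v_w\}$ for some symbol $w$. In the second case, $\ell\beta_e(b)$ is a non-zero scalar multiple of $w\beta_e(b')$. This is impossible, as $w\notin \kk$.

	If $e$ is $x+y=1$, the graded pieces are $\kk+\kk x$, $\kk u_x$ and $\kk u_y$, so $\ell$ is one of $u_x,v_x,u_y,v_y$. If $\ell=u_x$, then $\beta_e(b')\in \kk u_x$, and so $b\in \kk b_0$. If $\ell=v_x$, then $b\in \kk b_1$. In both cases we recover the arrow labelled by $\ell$. The same holds for $u_y$ and $v_y$.
\end{proof}

\begin{lemma}\label{converse}
	Let $j\geq 0$ and assume that $G_\Sigma\times \Gm^j$ embeds in $\Bir(X)$. Let $K\subset \kk(X)$ be the $\Gamma$-field of invariants of $U_\Sigma\times \Gm^j$, and let $r=\dim X-j-\operatorname{trdeg}_\kk K$. Then the following hold:
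	\begin{enumerate}
		\item\label{converse.1} There is a $\Gamma$-equivariant $\kk$-linear injection of $Z$ into a $K$-vector space of dimension at most $r-1$, on which $\Gamma$ acts semilinearly. In particular, $r\geq 2$.
		\item\label{converse.2} If $r=2$, then $\Sigma$ has a solution in $K$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Let $F\subset \kk(X)$ be the field of invariants of $\Gm^j$. A faithful action of a torus is generically free, so $F$ has transcendence degree $\dim X-j$. Suppose that a one-parameter subgroup $(g_s)_{s\in\kk}$ of $U_\Sigma$ acts trivially on $F$. For every non-zero semi-invariant $\varphi$ of $\Gm^j$, we have $g_s\varphi=c(s)\varphi$ with $c(s)\in F^*$. The function $c$ is rational in $s$ and satisfies $c(s+s')=c(s)c(s')$, so $c=1$. As the semi-invariants generate $\kk(X)$, the subgroup is trivial. We may thus identify $\uu$ with a subalgebra of $\Der_\kk(F)$, compatibly with the action of $\Gamma$. Its field of constants is $K$, and $\dim_F F\uu=r$ by Rosenlicht's theorem \cite{Rosenlicht}.

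	\ref{converse.1} Let $\zeta_1,\ldots,\zeta_q\in Z$ be a basis of $FZ$ over $F$. Write $z\in Z$ as $\sum \lambda_i\zeta_i$. For $\xi\in \uu$, we have $0=[\xi,z]=\sum \xi(\lambda_i)\zeta_i$, so $\lambda_i\in K$. Hence $KZ$ has dimension $q$ over $K$, and it remains to see that $q<r$. Otherwise, every $\xi\in \uu$ can be written as $\sum f_i\zeta_i$. Since $\xi$ commutes with $Z$, the $f_i$ are killed by $FZ=F\uu$. Then $\uu$ is abelian, which is false.

	\ref{converse.2} Now $q=1$. Set $\zeta=\zeta_1$ and write $z=\lambda(z)\zeta$, where $\lambda\colon Z\to K$ is injective. Choose $\eta\in \uu\setminus F\zeta$, and write each $\xi\in \uu$ as $f_\xi\eta+g_\xi\zeta$. The relations $[\zeta,\xi]=0$ and $[\eta,\xi]\in F\zeta$ give $\zeta(f_\xi)=\zeta(g_\xi)=\eta(f_\xi)=0$. Therefore
	\[
	\lambda([\xi,\xi'])=f_\xi\,\eta(g_{\xi'})-f_{\xi'}\,\eta(g_\xi),
	\]
	and this alternating form has rank at most two. Its rank is twice that of the non-zero bilinear form $(a,b)\mapsto \lambda(ab)$. Hence there exist $\kk$-linear maps $\alpha\colon A\to K$ and $\beta\colon B\to K$ with $\lambda(ab)=\alpha(a)\beta(b)$. They are injective by Remark \ref{remarkgroup} \ref{nozero}.

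	For a letter $\ell$, set $\bar\ell=\alpha(a'_\ell)/\alpha(a_\ell)$. For any non-zero $b\in B$, this is the ratio of the derivations $a'_\ell b$ and $a_\ell b$, so $\ell\mapsto \bar\ell$ is $\Gamma$-equivariant. Thus $x\mapsto \bar x=\bar u_x\bar v_x$ is a $\Gamma$-equivariant map from the set of symbols to $K$. Each arrow $b\xrightarrow{\ell}b'$ gives $\beta(b')=\bar\ell\beta(b)$. For an equation $xy=z$, we get
	\[
	\bar u_x\bar u_y\beta(b_0)=\bar u_z\beta(b_3),\qquad \bar v_x\bar v_y\beta(b_3)=\bar v_z\beta(b_0),
	\]
	and so $\bar x\bar y=\bar z$. For an equation $x+y=1$, we get $\bar x=\beta(b_3)/\beta(b_0)$ and $\bar y=1-\bar x$. These two elements do not lie in $\kk$, because $\beta$ is injective. We have found a solution of $\Sigma$.
\end{proof}

Taking $\Gamma$ trivial, we obtain the following result for threefolds.

\begin{proposition}\label{dim3}
	From equations with integer coefficients defining a closed subset $Y\subset \mathbb{A}^m$, one can compute a unipotent group $U$ with the following property. For every smooth projective curve $C$, the group $U$ embeds in $\Bir(C\times \PP^2)$ if and only if there is a rational map $C\rmap Y$ whose first coordinate is not constant.
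\end{proposition}

\begin{proof}
	Mark the first unknown in the equations of $Y$, let $\Sigma$ be the elementary system given by Lemma \ref{elementary}, and let $U=U_\Sigma$. One implication is Lemma \ref{existence}. Conversely, assume that $U$ embeds in $\Bir(C\times \PP^2)$, and use the notation of Lemma \ref{converse}. If $r=3$, then $K=\kk$ and $\dim Z\leq 2$, contradicting Remark \ref{remarkgroup} \ref{free}. So $r=2$, the field $K$ has transcendence degree one, and $\Sigma$ has a solution in $K$. If $C$ is rational, then $K\simeq \kk(C)$ by L\"uroth's theorem. Otherwise, the orbits of $U$ are contracted by the projection to $C$, so $\kk(C)\subset K$. This is an equality, since $\kk(C)$ is algebraically closed in $\kk(C\times \PP^2)$.
\end{proof}

For instance, if $Y$ is an affine model of an irrational curve $C$ defined over $\QQ$, then $U$ embeds in $\Bir(C\times \PP^2)$ but not in $\Bir(\PP^3)$.

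\section{Dimension four and higher}\label{sec:higher}

We fix the elliptic curve
\[
E\colon\quad y^2=f(x)=(x-2)(x-3)(x-6).
\]
Its $j$-invariant $35152/9$ is not an integer, so $E$ has no complex multiplication. We also fix one of the two simple zeros $p_0\in E$ of the function $x$.

For $i=1,2$, let $C_i$ be a smooth projective curve and let $z_i\in \kk(C_i)$ be a function of odd degree $d_i$. Let $K$ be an extension of odd degree of $\kk(C_1\times C_2)$. We set $L=K(w_1,w_2)$, where $w_i^2=f(z_i)$. The field $\kk(z_1,w_1,z_2,w_2)=\kk(E\times E)$ has degree $4$ over $\kk(z_1,z_2)$, while $K$ has odd degree. Hence $[L:K]=4$. The field $\kk(C_i)(w_i)$ defines a double cover $\tilde C_i\to C_i$, with a morphism $\pi_i=(z_i,w_i)\colon \tilde C_i\to E$ of degree $d_i$, and both extensions in the tower
\[
\kk(E\times E)\subset \kk(\tilde C_1\times \tilde C_2)\subset L
\]
have odd degree. Let $\Lambda_i\subset E(L)$ be the subgroup formed by the origin and the points $(x,w_iy)$ with $x,y\in K$. These are the points of $E(K(w_i))$ which the involution $w_i\mapsto -w_i$ sends to their opposite. The constant elements of $\Lambda_i$ form the group $E[2]$.

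The degree is a positive definite quadratic form on the morphisms $\tilde C_i\to E$ modulo constants. We denote by $\langle\ ,\ \rangle$ the symmetric bilinear form with $\langle\varphi,\varphi\rangle=\deg\varphi$, and we set
\[
c(\varphi)=\frac{\langle\varphi,\pi_i\rangle}{d_i},\qquad \delta(\varphi)=\frac{\deg\varphi}{d_i}-c(\varphi)^2\geq 0.
\]
Thus $d_i\delta(\varphi)$ is the squared distance from $\varphi$ to the line spanned by $\pi_i$.

\begin{definition}\label{admissible}
	A triple $(K,z_1,z_2)$ as above is \emph{admissible} if the following hold for $i=1,2$:
	\begin{enumerate}
		\item\label{adm.1} every element of $\Lambda_i$ is defined over $\kk(\tilde C_i)$, and so is a morphism $\tilde C_i\to E$;
		\item\label{adm.2} $2g(\tilde C_i)-2\leq 6d_i$;
		\item\label{adm.3} $\delta(\varphi)\geq 1/36$ for every $\varphi\in \Lambda_i$ which does not belong to $\ZZ\pi_i+E[2]$.
	\end{enumerate}
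\end{definition}

To test whether two points of $E(L)$ are proportional, we use conics, as in \cite{KimRoush}.

\begin{definition}
	Let $\Phi,\Psi\in E(L)$ with $\Phi\neq 0$. We write $\Phi\parallel \Psi$ if $\Psi=0$, or if $\Psi\neq 0$ and each of the $500$ equations
	\begin{equation}\label{conic}
		x(\Phi)\,u^2+(x(\Psi)-b)\,v^2=1,\qquad b=7,8,\ldots,506,
	\end{equation}
	has a solution $(u,v)\in L^2$.
\end{definition}

\begin{remark}\label{tsen}
	If $\Phi$ is not constant, then $\Phi\parallel n\Phi$ for all $n\in \ZZ$. Indeed, for $n\neq 0$, the equations \eqref{conic} define smooth conics over the field $\kk(x(\Phi),y(\Phi))\simeq\kk(E)$, and these are rational by Tsen's theorem.
\end{remark}

In the other direction, we only get an inequality.

\begin{lemma}\label{inequality}
	Let $T$ be a smooth projective surface without rational curves, such that $L$ is an extension of odd degree of $\kk(T)$. Let $\Phi,\Psi\colon T\to E$ be morphisms, such that $\Phi$ is not constant and the divisor $D=\Phi^*(p_0)$ is reduced. If $\Phi\parallel\Psi$, then
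	\[
	500\,\deg(\Phi,\Psi)\leq K_T\cdot D,
	\]
	where $\deg(\Phi,\Psi)$ is the degree of the morphism $(\Phi,\Psi)\colon T\to E\times E$, taken to be zero if it is not dominant.
\end{lemma}

\begin{proof}
	Let $D_j$ be the components of $D$, let $g_j\geq 1$ be the genus of the normalization $\tilde D_j$ of $D_j$, and let $n_j\geq 0$ be the degree of $\Psi\colon \tilde D_j\to E$. Then $\deg(\Phi,\Psi)=\sum n_j$. We claim that $500\,n_j\leq 2g_j-2$. This is clear if $n_j=0$, so we assume that $n_j>0$.

	By Springer's theorem on extensions of odd degree, each equation \eqref{conic} has a solution in $\kk(T)$. Along $D_j$, the function $x(\Phi)$ has valuation $1$ and $x(\Psi)-b$ has valuation $0$. The first term of \eqref{conic} is therefore zero or of odd valuation, and the second is zero or of even valuation. It follows that the second term restricts to $1$ on $D_j$, and that $x(\Psi)-b$ is a square in $\kk(D_j)$. The functions $x-b$ have $1000$ zeros on $E$ in total, all simple. Above each of them, all the ramification indices of $\Psi\colon\tilde D_j\to E$ are even, which contributes at least $n_j/2$ to the ramification divisor. The claim follows from the Riemann--Hurwitz formula.

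	Since $D_j$ lies in a fibre of $\Phi$, we have $D_j^2\leq 0$. By adjunction, $2g_j-2\leq K_T\cdot D_j$, and we conclude by summing over $j$.
\end{proof}

\begin{lemma}\label{integers}
	Let $(K,z_1,z_2)$ be admissible. Then the following hold:
	\begin{enumerate}
		\item\label{integers.1} If $\varphi_1\in\Lambda_1$ and $\varphi_2\in \Lambda_2$ satisfy $\pi_1+\pi_2\parallel \varphi_1+\varphi_2$, then there exists $n\in \ZZ$ such that $2\varphi_1=2n\pi_1$ and $2\varphi_2=2n\pi_2$.
		\item\label{integers.2} For $a,b,c\in \ZZ$, we have $2a\pi_1+2\pi_2\parallel 2c\pi_1+2b\pi_2$ if and only if $c=ab$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	\ref{integers.1} By Definition \ref{admissible} \ref{adm.1}, the points $\Phi=\pi_1+\pi_2$ and $\Psi=\varphi_1+\varphi_2$ are morphisms from $T=\tilde C_1\times \tilde C_2$ to $E$. The surface $T$ contains no rational curve. The differential of $\Phi$ vanishes at finitely many points, so $D=\Phi^*(p_0)$ is reduced. By Definition \ref{admissible} \ref{adm.2},
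	\[
	K_T\cdot D=(2g(\tilde C_1)-2)\,d_2+(2g(\tilde C_2)-2)\,d_1\leq 12\,d_1d_2.
	\]
	The morphism $(\Phi,\Psi)$ is the sum of the morphisms $(\pi_i,\varphi_i)\colon \tilde C_i\to E\times E$. Translations and multiplication by $-1$ act trivially on the N\'eron--Severi group of $E\times E$, so $\deg(\Phi,\Psi)$ is the intersection number of the cycles $(\pi_i,\varphi_i)_*[\tilde C_i]$. We deduce that
	\[
	\deg(\Phi,\Psi)=\deg\pi_1\deg\varphi_2+\deg\pi_2\deg\varphi_1-2\langle\pi_1,\varphi_1\rangle\langle\pi_2,\varphi_2\rangle.
	\]
	Indeed, both sides are bilinear in the numerical classes of the two cycles. They agree on the classes of $E\times\{0\}$, $\{0\}\times E$ and the diagonal, which span the N\'eron--Severi group over $\QQ$ because $E$ has no complex multiplication. Dividing by $d_1d_2$ and applying Lemma \ref{inequality}, we get
	\[
	(c(\varphi_1)-c(\varphi_2))^2+\delta(\varphi_1)+\delta(\varphi_2)\leq \frac{12}{500}<\frac{1}{36}.
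	\]
	By Definition \ref{admissible} \ref{adm.3}, there exist integers $n_i$ with $\varphi_i\in n_i\pi_i+E[2]$. Then $c(\varphi_i)=n_i$, and the inequality gives $n_1=n_2$.

	\ref{integers.2} If $c=ab$, we apply Remark \ref{tsen}. Conversely, we apply Lemma \ref{inequality} to $T=E\times E$, on which $2a\pi_1+2\pi_2$ is a smooth morphism. As $K_T=0$, the degree $(4ab-4c)^2$ of the corresponding endomorphism of $E\times E$ is zero.
\end{proof}

\begin{proposition}\label{uniform}
	From $P\in \ZZ[x_1,\ldots,x_m]$, one can compute a finite system $\Delta_P$ of polynomial equations with coefficients in $\ZZ[z_1,z_2]$ with the following property. For every admissible triple $(K,z_1,z_2)$, the system $\Delta_P$ has a solution in $K$ if and only if $P$ has a zero in $\ZZ^m$.
\end{proposition}

\begin{proof}
	By Lemma \ref{integers} \ref{integers.1} and Remark \ref{tsen}, the map $n\mapsto (2n\pi_1,2n\pi_2)$ is a bijection from $\ZZ$ onto
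	\[
	\{(2\varphi_1,2\varphi_2)\ ;\ \varphi_1\in \Lambda_1,\ \varphi_2\in \Lambda_2,\ \pi_1+\pi_2\parallel \varphi_1+\varphi_2\}.
	\]
	Under this bijection, the integer $1$ is $(2\pi_1,2\pi_2)$, addition is given by the group law of $E$, and multiplication is expressed by Lemma \ref{integers} \ref{integers.2}. Decomposing $P$ into additions and multiplications, we translate the existence of an integer zero into the existence of finitely many elements of $\Lambda_1$, $\Lambda_2$, $E(L)$ and $L$, subject to conditions which involve only the group law, the points $\pi_1,\pi_2$ and the equations \eqref{conic}.

	We write the elements of $L$ in the basis $1,w_1,w_2,w_1w_2$ over $K$. The conditions become a Boolean combination of polynomial equations over $\ZZ[z_1,z_2]$, which does not depend on the triple. An inequation $h\neq 0$ is replaced by $hh'=1$ with a new unknown $h'$, and a disjunction of two systems is replaced by the system of the pairwise products of their equations. This gives $\Delta_P$.
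\end{proof}

It remains to produce admissible triples. Let $V\subset \PGL_2(\kk)$ be the Klein four-group generated by $t\mapsto -t$ and $t\mapsto 1/t$, and let $V\times V\simeq (\ZZ/2\ZZ)^4$ act on $\PP^1\times \PP^1$ factorwise. The parity argument in the next proof is a simple instance of a degree formula (compare \cite{Merkurjev}), and the argument with differential forms goes back to the work of de Franchis on double planes.

\begin{lemma}\label{rationalcase}
	Let $S$ be a rational surface with a birational action of $V\times V$, and let $(t_1,t_2)\colon S\rmap \PP^1\times\PP^1$ be an equivariant rational map. Set $z_i=6/(t_i-2)$. Then $(\kk(S),z_1,z_2)$ is admissible.
\end{lemma}

\begin{proof}
	We may assume that $S$ is smooth and projective, that the action is regular and that $(t_1,t_2)$ is a morphism. Let $M_i=t_i^*\mathcal{O}_{\PP^1}(1)$. The preimage of $V$ in $\SL_2(\kk)$ is the quaternion group $Q$, and a representation of $Q$ on which the central involution acts by $-1$ has even dimension. The group $Q\times Q$ acts on the line bundles $M_1$, $M_2$ and $M_1\otimes M_2$, and on each of them the central involution of at least one factor acts by $-1$. Their Euler characteristics are therefore even. As $\chi(\mathcal{O}_S)=1$, the number
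	\[
	M_1\cdot M_2=\chi(\mathcal{O}_S)-\chi(M_1)-\chi(M_2)+\chi(M_1\otimes M_2)
	\]
	is odd. Hence $K=\kk(S)$ is an extension of odd degree of $\kk(t_1,t_2)=\kk(z_1,z_2)$. Let $\kk(C_i)$ be the algebraic closure of $\kk(t_i)$ in $K$. Then $d_1$, $d_2$ and $[K:\kk(C_1\times C_2)]$ are odd. Moreover $C_i\simeq \PP^1$ by L\"uroth's theorem, and $t_i\colon C_i\to \PP^1$ is equivariant for the $i$-th factor $V$. We now check the three conditions of Definition \ref{admissible}.

	\ref{adm.1} Let $\varphi=(x,w_iy)\in \Lambda_i$, and let $\omega$ be a non-zero regular $1$-form on $E$. On a smooth projective model of $K(w_i)$, the forms $\varphi^*\omega$ and $\pi_i^*\omega$ are regular, and both change sign under $w_i\mapsto -w_i$. Their wedge product is invariant, so it is the pullback of a rational $2$-form on $S$. This form has no pole, because a pole would persist on the double cover. Since $S$ is rational, it is zero. Thus $dx\wedge dz_i=0$, so $x$ and $y$ are algebraic over $\kk(z_i)$ and belong to $\kk(C_i)$.

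	\ref{adm.2} The values $z_i=\infty,6,3,2$ correspond to $t_i=2,3,4,5$. Let $\Theta=\{2,3,4,5\}\subset \PP^1$. The cover $\tilde C_i\to C_i$ is branched at the points of $t_i^{-1}(\Theta)$ where the ramification index $e_p$ of $t_i$ is odd. If $\nu$ is the number of these points, then $2g(\tilde C_i)-2=\nu-4\leq 4d_i$.

	\ref{adm.3} The four translates of $\Theta$ under $V$ are pairwise disjoint, and $t_i$ has the same amount of ramification above each of them. The total ramification is $2d_i-2$, so
	\[
	\rho=\sum_{p\in t_i^{-1}(\Theta)}(e_p-1)<\frac{d_i}{2}.
	\]
	Since $e_p\leq 2(e_p-1)$ whenever $e_p\geq 2$, at least $4d_i-2\rho$ points of $t_i^{-1}(\Theta)$ are unramified. Hence $\nu>3d_i$. Every $\varphi\in \Lambda_i$ maps the $\nu$ fixed points of the involution of $\tilde C_i$ into $E[2]$. If $\varphi$ is not constant, it follows that $\deg\varphi\geq \nu/4>3d_i/4$.

	Now let $\varphi\in\Lambda_i$ lie outside $\ZZ\pi_i+E[2]$. Subtracting an integer multiple of $\pi_i$ does not change $\delta(\varphi)$, so we may assume that $|c(\varphi)|\leq 1/2$. Then $\varphi$ is not constant, and $\delta(\varphi)>3/4-1/4=1/2$.
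\end{proof}

\begin{lemma}\label{genustwo}
	Let $C_1,C_2$ be curves of genus two, and let $z_i\in \kk(C_i)$ have degree $3$. Then $(\kk(C_1\times C_2),z_1,z_2)$ is admissible.
\end{lemma}

\begin{proof}
	By symmetry, we only consider $i=1$. An element $\varphi$ of $\Lambda_1$ is a morphism $\tilde C_1\times C_2\to E$, hence the sum of a morphism on $\tilde C_1$ and a morphism on $C_2$. The second one is constant, because $\varphi$ changes sign under the involution of $\tilde C_1$. This proves \ref{adm.1}. The cover $\tilde C_1\to C_1$ has at most $12$ branch points, so $2g(\tilde C_1)-2\leq 16$, which gives \ref{adm.2}. Finally, $2\langle\varphi,\pi_1\rangle\in \ZZ$, so $36\,\delta(\varphi)\in \ZZ$. If $\delta(\varphi)=0$, then $3c(\varphi)^2=\deg\varphi$ is an integer, so the rational number $c(\varphi)$ is an integer. Then $\varphi-c(\varphi)\pi_1$ has degree zero and lies in $E[2]$. This proves \ref{adm.3}.
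\end{proof}

\begin{proof}[\bf{Proof of Theorem \ref{TheoremA}}]
	Let $\Gamma=V\times V$. We form a $\Gamma$-system with no marked unknown as follows. Its unknowns are $t_1,t_2,z_1,z_2$ and those of $\Delta_P$. Its equations are those of $\Delta_P$, the equations $(t_i-2)z_i=6$, and the equations saying that $\Gamma$ acts on $(t_1,t_2)$ as on the coordinates of $\PP^1\times \PP^1$. Each of the latter has the form $\gamma t_i=\pm t_i$ or $t_i\cdot\gamma t_i=\pm 1$. Let $\Sigma$ be the associated elementary system (Lemma \ref{elementary}), and set $G_P=G_\Sigma$. Every step of this construction is effective.

	Assume \ref{A1}. By Lemma \ref{rationalcase} and Proposition \ref{uniform}, our system has a solution in the faithful $\Gamma$-field $\kk(\PP^1\times \PP^1)$, and hence so does $\Sigma$. By Lemma \ref{existence}, the group $G_P\times \Gm^{n-4}$ embeds in $\Bir(\PP^1\times \PP^1\times \PP^2\times \mathbb{A}^{n-4})\simeq \Bir(\PP^n)$. This gives \ref{A2}, which clearly implies \ref{A3}.

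	Assume \ref{A3}, and apply Lemma \ref{converse} with $j=n-4$. The field $K$ is the function field of a variety $S$ dominated by $X$. So $S$ is rationally connected, and $2\leq r\leq 4-\dim S$. Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $K$. It acts $K$-linearly on the space of Lemma \ref{converse} \ref{converse.1}, and all its characters occur in $Z$ by Remark \ref{remarkgroup} \ref{free}. Hence $|\Gamma_0|\leq r-1\leq 3$, and $\Gamma/\Gamma_0$ contains $(\ZZ/2\ZZ)^3$. This group does not embed in $\PGL_2(\kk)$, so $S$ is neither a point nor a curve. Therefore $S$ is a rational surface and $r=2$. By Lemmas \ref{converse} \ref{converse.2} and \ref{elementary}, our system has a solution in $K$. The resulting triple $(K,z_1,z_2)$ is admissible by Lemma \ref{rationalcase}, and Proposition \ref{uniform} gives \ref{A1}.
\end{proof}

\begin{proof}[\bf{Proof of Theorem \ref{TheoremB}}]
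	The curves $C_1$ and $C_2$ are not isomorphic, since only $C_2$ has an automorphism of order five. On each of them, the function $y+s^3$ has degree $3$. We take $\Gamma$ trivial, and add to $\Delta_P$ the equations
	\[
	y_1^2=s_1^6+1,\qquad y_2^2=s_2^6+s_2,\qquad z_1=y_1+s_1^3,\qquad z_2=y_2+s_2^3,
	\]
	where $s_i,y_i,z_i$ are now unknowns and $s_1,s_2$ are marked. Let $\Sigma$ be the associated elementary system, let $G=U_\Sigma\times \Gm^{n-2}$, and let $X=C_1\times C_2\times \PP^n$. It suffices to show that $G$ embeds in $\Bir(X)$ if and only if $P$ has an integer zero.

	If $P$ has an integer zero, then $\Sigma$ has a solution in $\kk(C_1\times C_2)$ by Lemma \ref{genustwo}, Proposition \ref{uniform} and Lemma \ref{elementary}. Hence $G$ embeds in $\Bir(X)$ by Lemma \ref{existence}.

	Conversely, assume that $G$ embeds in $\Bir(X)$, and apply Lemma \ref{converse} with $j=n-2$. The orbits of $G$ are rational, so they are contracted by the projection to $C_1\times C_2$, and $K$ contains $\kk(C_1\times C_2)$. Since $r\geq 2$, we get $r=2$ and $\operatorname{trdeg}_\kk K=2$. As $\kk(C_1\times C_2)$ is algebraically closed in $\kk(X)$, it is equal to $K$. So our system has a solution in $\kk(C_1\times C_2)$, and $(s_i,y_i)$ defines a non-constant morphism $C_1\times C_2\to C_i$. A curve has only finitely many non-constant morphisms to a curve of genus two, so this morphism factors through one of the projections. A non-constant morphism between curves of genus two is an isomorphism, so it is the $i$-th projection followed by an automorphism of $C_i$. Thus $z_i$ is a function of degree $3$ on $C_i$, and $P$ has an integer zero by Lemma \ref{genustwo} and Proposition \ref{uniform}.
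\end{proof}

\end{document}
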